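\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Entropy and the Singular Strata of Varifolds]{An Entropy Proof of the Naber--Valtorta Theorem\\ for Stationary Varifolds}
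\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Naber and Valtorta proved that the singular strata $S^k(I)$ of an integral varifold with bounded mean curvature are $k$-rectifiable, and that the quantitative strata satisfy $\Vol(B_r(S^k_{\epsilon,r}))\leq C_\epsilon r^{n-k}$. We give a short proof of these results in their original generality, including the almost everywhere uniqueness of the plane of symmetry of the tangent cones.

We place a measure on the stratum, let it evolve by the heat equation, and differentiate an entropy. The derivative is bounded above by the error term in the monotonicity formula, and one integration in time gives the volume estimate. The same identity shows that Hausdorff measure on the stratum has a density, as do its linear images, and this produces a tangent plane. The proof uses no Reifenberg parametrization, no cone splitting, and no induction on scales or on the density.
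\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $I$ be an integral $m$-varifold with bounded mean curvature in a Riemannian manifold $M^n$. Its support is stratified by the sets
\begin{equation}\label{e:strata}
S^k(I)=\{x:\text{ no tangent cone at $x$ is $(k+1)$-symmetric}\},
\end{equation}
and the dimension reduction argument of Federer and Almgren gives $\dim S^k(I)\leq k$. Simon \cite{Si95} obtained rectifiability for singular sets in multiplicity one classes. Cheeger and Naber \cite{CN} introduced quantitative strata for minimal currents and bounded the volume of their $r$-neighborhoods by $C_\eta r^{n-k-\eta}$ for every $\eta>0$. Naber and Valtorta \cite{NV20} removed the loss $\eta$ and proved that every stratum is rectifiable. The purpose of this paper is to give a simpler proof of their theorem.

We first recall the definitions. Write $\mu_I$ for the weight measure of $I$. For $x\in\spt\mu_I$ and $r<\inj(x)$, let $I_{x,r}$ be the image of $I\res B_r(x)$ under $r^{-1}\exp_x^{-1}$. Fix once and for all a rotation invariant distance $d$ which induces varifold convergence in the open unit ball of $\R^n$.

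\begin{definition}
A varifold in a Euclidean space is \emph{$k$-symmetric} if it is invariant under the dilations about the origin and under the translations along some $k$-plane. A ball $B_r(x)\subseteq M$ as above is \emph{$(k,\epsilon)$-symmetric} if $d(I_{x,r},\bC)<\epsilon$ for some $k$-symmetric integral varifold $\bC$ in $T_xM$.
\end{definition}

\begin{definition}
Fix $p\in M$. The \emph{quantitative stratum} $S^k_{\epsilon,r}(I)$ is the set of $x\in\spt\mu_I\cap B_1(p)$ such that none of the balls $B_s(x)$, $r\leq s<1$, is $(k+1,\epsilon)$-symmetric. We put $S^k_\epsilon(I)=\bigcap_{r>0}S^k_{\epsilon,r}(I)$. In \eqref{e:strata} we likewise consider only $x\in\spt\mu_I\cap B_1(p)$.
\end{definition}

\subsection{Results for Varifolds with Bounded Mean Curvature}

Let $0\leq k\leq m<n$ and $m\geq1$. We assume that
\begin{equation}\label{e:manifold}
|\sec|\leq K\quad\text{and}\quad \inj\geq K^{-1}\quad\text{on }B_2(p),
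\end{equation}
and that, for all vector fields $X$ compactly supported in $B_2(p)$,
\begin{equation}\label{e:varifold}
\Big|\int\dive_IX\,d\mu_I\Big|\leq H\int|X|\,d\mu_I,\qquad \mu_I(B_2(p))\leq\Lambda .
\end{equation}
The following three statements are the main theorems of \cite{NV20}.

\begin{theorem}[Minkowski Estimate]\label{t:mink}
Assume \eqref{e:manifold} and \eqref{e:varifold}. For every $\epsilon>0$ there is $C_\epsilon=C(n,K,H,\Lambda,\epsilon)$ such that, for all $r>0$,
\[
\Vol\big(B_r(S^k_{\epsilon,r}(I))\cap B_1(p)\big)\leq C_\epsilon r^{n-k}.
\]
\end{theorem}

\begin{theorem}[Structure of the $\epsilon$-Strata]\label{t:eps}
Under the same assumptions,
\[
\Vol\big(B_r(S^k_\epsilon(I))\cap B_1(p)\big)\leq C_\epsilon r^{n-k},\qquad \cH^k(S^k_\epsilon(I))\leq C_\epsilon .
\]
The set $S^k_\epsilon(I)$ is $k$-rectifiable. At $\cH^k$-almost every point $x$ of it, there is exactly one $k$-plane $V\subseteq T_xM$ along which all tangent cones at $x$ are invariant.
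\end{theorem}

\begin{theorem}[Structure of the Classical Strata]\label{t:classical}
Under the same assumptions, $S^k(I)$ is countably $k$-rectifiable. At $\cH^k$-almost every point $x$ of it, there is exactly one $k$-plane $V\subseteq T_xM$ along which all tangent cones at $x$ are invariant.
\end{theorem}

\subsection{Results for Minimizing Hypersurfaces}

As in \cite{NV20}, the results for minimizing hypersurfaces follow by $\epsilon$-regularity. Let $A$ be the second fundamental form. The \emph{regularity scale} $r_I(x)$ is the supremum of the $r\leq1$ such that $I$ is smooth in $B_r(x)$ with $|A|\leq r^{-1}$ there. It is zero on the singular set.

\begin{theorem}[Minimizing Hypersurfaces]\label{t:min}
Let $n\geq8$ and assume \eqref{e:manifold}. Let $I$ be an area minimizing integral $(n-1)$-current without boundary in $B_2(p)$, with $\mu_I(B_2(p))\leq\Lambda$. Put $Z_r=\{x\in\spt\mu_I\cap B_1(p):r_I(x)<r\}$. Then, with $C=C(n,K,\Lambda)$,
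\[
\Vol\big(B_r(Z_r)\cap B_1(p)\big)\leq Cr^8,\qquad \mu_I\big(B_r(Z_r)\cap B_1(p)\big)\leq Cr^7 .
\]
In particular $r_I^{-1}$ and $|A|$ are bounded in weak $L^7(\mu_I\res B_1(p))$. Moreover $\Sing(I)\cap B_1(p)$ is $(n-8)$-rectifiable, with $\cH^{n-8}$-measure at most $C$.
\end{theorem}

\subsection{Outline of Proofs and Techniques}

The proof in \cite{NV20}, like its predecessor \cite{NV17} for harmonic maps, has three parts. An $L^2$-approximation theorem bounds the distance of a measure from a $k$-plane by the drop of the density. A Reifenberg theorem turns such bounds into measure estimates and rectifiability, by building approximating manifolds scale by scale. An inductive covering cuts the stratum into pieces to which the Reifenberg theorem applies.

The covering was later shortened in \cite{NV18}, and the Reifenberg theorem was strengthened by Mi\'skiewicz \cite{Mi} and by Edelen, Naber and Valtorta \cite{ENV}. For rectifiability one may instead use the criterion of Azzam and Tolsa \cite{AT}. See \cite{DV} for a recent survey. All the proofs we know of rest on a multiscale construction of approximating surfaces or graphs.

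We keep the first part, in a pointwise form, and replace the other two by a computation. Let $\mu$ be a probability measure on the stratum, let $u$ solve $\partial_tu=\frac12\Delta u$ with initial datum $\mu$, and set
\begin{equation}\label{e:w}
w=\log\big((2\pi t)^{\frac{n-k}{2}}u\big)+\frac t2|\nabla\log u|^2,\qquad \cE(t)=\int_{\R^n}uw\,dy .
\end{equation}
The function $w$ measures the logarithm of a $k$-dimensional density: for the model measure $\theta\,\cH^k\res L$, with $L$ a $k$-plane, it is identically $\log\theta$. We show that
\[
t\,\cE'(t)\leq C\int W(x,\sqrt t)\,d\mu(x)+C\sqrt t,
\]
where $W(x,r)$ is a weighted form of the density drop at scale $r$. The monotonicity formula says that $\int_0^1W(x,r)\frac{dr}r\leq C$, so $\cE(1)\leq\cE(r^2)+C$. If $\mu$ is uniformly distributed on $N$ points which are $r$-separated, then $\cE(1)\geq-C$ and $\cE(r^2)\leq C-\log(Nr^k)$. Hence $N\leq Cr^{-k}$, which is Theorem \ref{t:mink}.

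No covering is needed, for two reasons. Our approximation theorem holds at every scale, whether or not the density is pinched there. Also, the errors are integrated against a probability measure, so they need not be small and no upper bound on $\mu(B_r)$ is required in advance.

For rectifiability, we show that $(\partial_t-\frac12\Delta)(uw)$ is integrable when $\mu$ is Hausdorff measure on the stratum. A Fatou-type argument then shows that the nonzero blow-ups of $\mu$ at a typical point are flat and have the same multiplicity. This remains true after any linear change of variables. Since linear maps distort the area of different planes differently, the blow-ups all lie on one plane.

Several ingredients are borrowed. Theorem \ref{t:approx} is a variant of the $L^2$-approximation theorem of \cite{NV20} and rests on the same two geometric facts. The time derivatives of entropy and Fisher information are classical \cite{St,Vi}, as is the covariance formula for $\nabla^2\log u$ \cite{HN}. The functional $\cE$ resembles the entropies of Perelman and Ni \cite{Ni}, but its two terms have the opposite relative sign. Dimension has been computed from Gaussian smoothing by Wu and Verd\'u \cite{WV}, and from sums of entropy over scales by Hochman and Shmerkin \cite{HS}. Densities with respect to ellipsoids are studied in \cite{CGTW}. We have not found an earlier use of $\cE$ for packing estimates or rectifiability.

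The proofs of Theorems \ref{t:mink}--\ref{t:classical} use no result of \cite{NV20}, no Reifenberg theorem, and none of the density criteria of Marstrand, Mattila or Preiss. The background they need is recalled in the next section.

\section{Preliminaries}

\subsection{Local Coordinates}\label{ss:chart}

We use the harmonic coordinates of Jost and Karcher \cite{JK}; see also \cite{HH}. They provide $\rho=\rho(n,K,H)\in(0,1)$, which may be decreased at will, with the following property. After distances are multiplied by $\rho^{-1}$, each point of the original ball $B_1(p)$ is the origin of a chart $B_{20}\subseteq\R^n$, lying inside the original $B_2(p)$, on which
\begin{equation}\label{e:chart}
\tfrac12\Id\leq g\leq2\Id,\quad|\partial g|\leq1,\quad|\sec|\leq1,\quad\inj\geq1,\quad H\leq1,\quad\mu_I(B_{20})\leq\Lambda .
\end{equation}
Here we have renamed $\rho^{-m}\Lambda$ as $\Lambda$. By volume comparison, $C(n,K,\rho)$ of the coordinate unit balls cover $B_1(p)$. From now on we work in one such chart. Balls and norms are Euclidean unless we say otherwise.

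Along a short geodesic, $D\exp_x(v)$ differs from parallel transport by $O(|v|^2)$, by the Jacobi equation. Parallel transport differs from $\Id$ by $O(|v|)$, since the Christoffel symbols are bounded. Thus
\begin{equation}\label{e:exp}
|D\exp_x(v)-\Id|\leq C(n)|v|\qquad\text{for }x\in\overline B_1,\ |v|_g\leq1 .
\end{equation}
So blow-ups may be computed in the chart instead of in normal coordinates.

Fix $k$ and $\epsilon$. For $r\geq0$, let $\Sigma_r$ be the set of $x\in\overline B_1\cap\spt\mu_I$ such that no geodesic ball about $x$ with positive radius $s\in[r,1)$ is $(k+1,\epsilon)$-symmetric. These sets increase with $r$. They are compact, because $I_{x,s}$ depends continuously on $x$. Within $\overline B_1$ we have
\begin{equation}\label{e:incl}
S^k_{\epsilon,r}(I)\subseteq\Sigma_{r/\rho},\qquad S^k_\epsilon(I)\subseteq\Sigma_0 .
\end{equation}

\subsection{Bounded Mean Curvature and Monotonicity}

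Let $N_z$ be the $g(z)$-orthogonal projection onto the normal space of $I$ at $z$. We include the proof of the monotonicity formula to show that the metric causes no difficulty.

\begin{lemma}[Monotonicity]\label{l:mono}
Assume \eqref{e:chart}. There is $C=C(n,\Lambda)$ such that for $x\in B_2\cap\spt\mu_I$ and $0<r\leq1$,
\[
C^{-1}r^m\leq\mu_I(B_r(x))\leq Cr^m,\qquad\int_{B_2}\frac{|N_z(z-x)|^2}{|z-x|^{m+2}}\,d\mu_I(z)\leq C .
\]
\end{lemma}

\begin{proof}
Let $\varrho(z)=|z-x|_{g(x)}$. Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $0<s\leq12$ put
\[
\chi=\zeta(\varrho/s),\qquad\psi=-(\varrho/s)\,\zeta'(\varrho/s),\qquad\Theta(s)=s^{-m}\int\chi\,d\mu_I .
\]
Since $|g(z)-g(x)|\leq C\varrho$ and the Christoffel symbols are bounded, the field $X=\chi\cdot(z-x)$ satisfies
\[
\dive_IX=m\chi-\psi+\psi\varrho^{-2}|N_z(z-x)|_g^2+O\big(s(\chi+\psi)\big),\qquad|X|\leq Cs\chi .
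\]
We also have $s^{-m}\int\psi\,d\mu_I=s\Theta'+m\Theta$. The first variation bound therefore gives, for some $c=c(n)$,
\[
\frac d{ds}\Big((1+cs)^{m+1}\Theta(s)\Big)\geq s^{-m-1}\int\psi\varrho^{-2}|N_z(z-x)|_g^2\,d\mu_I\geq0 .
\]
This yields the upper mass bound. It yields the lower bound at points of density at least one, and these are dense in the support. Finally, integrate over $0<s\leq12$. For $z\in B_2$ we have $\varrho<6$, so $\int_0^{12}s^{-m-1}\psi\,ds$ is a positive constant times $\varrho^{-m}$.
\end{proof}

Our substitute for the density drop is the continuous function
\begin{equation}\label{e:W}
W(x,r)=\int_{B_2}\frac{r\,|N_z(z-x)|^2}{(r+|z-x|)^{m+3}}\,d\mu_I(z).
\end{equation}
Note that $\int_0^\infty(r+a)^{-m-3}dr=a^{-m-2}/(m+2)$. Lemma \ref{l:mono}, Fubini's theorem and dominated convergence give, for $x\in\overline B_1\cap\spt\mu_I$,
\begin{equation}\label{e:Wint}
\int_0^1W(x,r)\frac{dr}r\leq C(n,\Lambda),\qquad\lim_{r\to0}W(x,r)=0 .
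\end{equation}

\subsection{Compactness and Tangent Cones}\label{ss:compact}

We use Allard's compactness theorem \cite[6.4]{Al} in the following form.

\begin{theorem}[Allard]\label{t:allard}
Let $(g_j,I_j)$ satisfy \eqref{e:chart}, let $y_j\in\overline B_1\cap\spt\mu_{I_j}$, and let $r_j\to0$. Along a subsequence, $g_j(y_j)$ converges to some $g_\infty$, and $r_j^{-1}(I_j-y_j)$ converges to an integral varifold in $\R^n$ which is stationary for the constant metric $g_\infty$ and has $0$ in its support.
\end{theorem}

\begin{remark}
The rescaled metrics converge in $C^1$, and it is known that this suffices; see for instance \cite[Theorem 2.15]{DEGL}. In any codimension the reason is as follows. The limit is stationary and inherits the lower mass bound of Lemma \ref{l:mono}, so it is rectifiable by \cite[5.5]{Al}. At a point where it has a tangent plane, a diagonal argument reduces matters to the case where the limit is that plane with multiplicity $\theta$. The projections of the varifolds to the plane have integer multiplicities. These converge to $\theta$ in $L^1_{loc}$ by Allard's strong constancy lemma, in the version for varying integrands \cite[Lemma 3.2]{DDG}. So $\theta$ is an integer, as in \cite[Theorem 4.1]{DR}.
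\end{remark}

In particular tangent cones exist at every point of the support. They are stationary, integral and dilation invariant \cite[\S\S19, 42]{Si83}. We will use one more standard fact.
\begin{equation}\label{e:inv}
\begin{gathered}
\text{If $\bC$ is such a cone and $N_zv=0$ for $\mu_\bC$-a.e.\ $z\in B_1$,}\\
\text{then $\bC$ is invariant under translations along $v$.}
\end{gathered}
\end{equation}
Indeed, $N_zv=0$ almost everywhere by dilation invariance. Testing stationarity with $\varphi v$ gives $\int\partial_v\varphi\,d\mu_\bC=0$, and a rectifiable varifold is determined by its weight.

\subsection{Blow-ups of Measures}\label{ss:blow}

For a Radon measure $\mu$ on $\R^n$ put $\mu_{x,r}(U)=r^{-k}\mu(x+rU)$. A \emph{blow-up} of $\mu$ at $x$ is a weak limit of $\mu_{x,r_j}$ with $r_j\to0$; it may be zero. We use two textbook facts about a compact set $E$ with $\cH^k(E)<\infty$ and the measure $\mu=\cH^k\res E$.
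\begin{enumerate}
\item At $\mu$-a.e.\ point, $\limsup_{r\to0}r^{-k}\mu(B_r(x))>0$ \cite[Theorem 6.2]{Ma}.
\item $E$ is $k$-rectifiable if and only if, at $\mu$-a.e.\ point, $\mu_{x,r}$ converges as $r\to0$ to a positive multiple of $\cH^k\res L$ for some linear $k$-plane $L$ \cite[Theorems 11.6 and 11.8]{Si83}.
\end{enumerate}

\section{The Entropy of a Measure near \texorpdfstring{$k$}{k}-Planes}\label{s:entropy}

This section and the next concern subsets of $\R^n$ and do not involve varifolds. Fix $0\leq k<n$.

\subsection{Statement of the Packing and Rectifiability Theorem}

\begin{definition}\label{d:flat}
Let $q,J\geq0$ and $0\leq r_0\leq1$. A compact set $S\subseteq\R^n$ is \emph{$(q,J)$-flat above scale $r_0$} if there is a continuous function $b:S\times(0,1]\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item For each $x\in S$ we have $\int_0^1b(x,r)\frac{dr}r\leq J$ and $\lim_{r\to0}b(x,r)=0$.
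\item For each $y\in S$ and $r_0<r\leq1$ there is an affine $k$-plane $L_{y,r}$ such that
\begin{equation}\label{e:flat}
\dist(x,L_{y,r})^2\leq r^2\Big(1+\frac{|x-y|}r\Big)^qb(x,r)\qquad\text{for all }x\in S .
\end{equation}
\end{enumerate}
\end{definition}

\begin{theorem}[Packing and Rectifiability]\label{t:flat}
Let $S\subseteq\overline B_1$ be $(q,J)$-flat above scale $r_0$.
\begin{enumerate}
\item If $r>0$ and $r_0\leq r\leq1$, every $r$-separated subset of $S$ has at most $C(n,q,J)\,r^{-k}$ points.
\item If $r_0=0$, then $\cH^k(S)\leq C(n,q,J)$ and $S$ is $k$-rectifiable.
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $J$ need not be small, and planes at different points or scales need not be close to each other. On the other hand, \eqref{e:flat} is pointwise in $x$, while \cite{NV17,ENV,AT} assume only integral bounds. Theorem \ref{t:flat} does not recover those general results. Its hypothesis is what the monotonicity formula supplies.
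\end{remark}

\subsection{The Entropy Identity}

Let $\gamma_t(y)=(2\pi t)^{-n/2}e^{-|y|^2/2t}$. Let $\mu\neq0$ be a measure on $\R^n$ such that $\mu(B_R)$ grows at most polynomially. Put $u(y,t)=\gamma_t*\mu(y)$, define $w$ by \eqref{e:w}, and set
\[
F=(\partial_t-\tfrac12\Delta)(uw).
\]
We write $u_\mu,w_\mu,F_\mu$ when the measure has to be named. Consider the probability measures
\[
d\mu^{y,t}(x)=\frac{\gamma_t(y-x)}{u(y,t)}\,d\mu(x).
\]
Let $a(y,t)$ be the barycenter of $\mu^{y,t}$, and let $t\,\Gamma(y,t)$ be its covariance matrix. Differentiating under the integral sign gives
\begin{equation}\label{e:cov}
\nabla\log u=\frac{a-y}t,\qquad\nabla^2\log u=\frac{\Gamma-\Id}t .
\end{equation}

\begin{lemma}[Entropy Identity]\label{l:identity}
Let $P$ be the orthogonal projection onto any linear $k$-plane, and let $P^\perp=\Id-P$. Then, with the Hilbert--Schmidt norm on matrices,
\begin{equation}\label{e:identity}
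F=\frac u{2t}\Big(2\tr(P^\perp\Gamma)-|\Gamma-P|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $h=\log u$ and $\cL=\partial_t-\frac12\Delta-\nabla h\cdot\nabla$, so that $(\partial_t-\frac12\Delta)(uf)=u\,\cL f$ for every $f$. From $\partial_th=\frac12\Delta h+\frac12|\nabla h|^2$ and Bochner's formula we obtain
\[
\cL h=-\tfrac12|\nabla h|^2,\qquad\cL|\nabla h|^2=-|\nabla^2h|^2 .
\]
In $\cL w$ the terms $|\nabla h|^2$ cancel, and by \eqref{e:cov} we are left with
\[
\cL w=\frac{n-k}{2t}-\frac t2|\nabla^2h|^2=\frac1{2t}\big(n-k-|\Id-\Gamma|^2\big).
\]
Now write $\Id-\Gamma=P^\perp-(\Gamma-P)$ and expand the square.
\end{proof}

\subsection{Estimates on the Entropy}

Let $\mu$ now be a compactly supported probability measure. Then $uw$ and its derivatives have Gaussian decay in $y$, locally uniformly in $t>0$. Hence
\begin{equation}\label{e:derivative}
\cE'(t)=\int F(y,t)\,dy .
\end{equation}
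By \eqref{e:cov} and Jensen's inequality,
\[
t\int u\,|\nabla\log u|^2\,dy\leq\frac1t\iint|x-y|^2\gamma_t(y-x)\,dy\,d\mu(x)=n .
\]
Therefore, in terms of $D(t)=\sup_y\,(2\pi t)^{-k/2}\int e^{-|x-y|^2/2t}\,d\mu(x)$,
\begin{equation}\label{e:upper}
\cE(t)\leq\log D(t)+\frac n2,\qquad\int(uw)^+\,dy\leq\log^+D(t)+\frac n2 .
\end{equation}

\begin{lemma}[Almost Monotonicity]\label{l:error}
If $S$ is $(q,J)$-flat above scale $r_0$ and $\mu$ is a probability measure on $S$, then
\[
\int_{r_0^2}^1\int_{\R^n}F^+\,dy\,dt\leq C(n,q)J .
\]
\end{lemma}

\begin{proof}
Fix $y\in\R^n$ and $r_0^2<t\leq1$. Let $y'$ be a point of $S$ nearest to $y$, so that $|x-y'|\leq2|x-y|$ for all $x\in S$. Let $L=L_{y',\sqrt t}$, and let $P$ be the projection onto the linear plane parallel to $L$. The number $t\tr(P^\perp\Gamma)$ is the variance of $P^\perp x$ under $\mu^{y,t}$, so it is at most $\int\dist(x,L)^2\,d\mu^{y,t}$. By \eqref{e:identity} and \eqref{e:flat},
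\[
F(y,t)\leq\frac1t\int\Big(1+\frac{2|x-y|}{\sqrt t}\Big)^q\gamma_t(y-x)\,b(x,\sqrt t)\,d\mu(x).
\]
Integration in $y$ gives $\int F^+dy\leq C(n,q)\,t^{-1}\int b(x,\sqrt t)\,d\mu(x)$. It remains to integrate in $t$.
\end{proof}

\section{Proof of Theorem \ref{t:flat}: Packing and Rectifiability}

\subsection{The Packing Estimate}

Let $\mu$ be the uniform probability measure on $N$ points of $S$ which are $r$-separated. At time $1$ we have
\[
w\geq\log u\geq-\tfrac n2\log2\pi-\tfrac12(1+|y|)^2,\qquad\int|y|^2u\,dy\leq n+1,
\]
so $\cE(1)\geq-C(n)$. At time $r^2$, separation gives $D(r^2)\leq C(n)/(Nr^k)$. By \eqref{e:derivative}, Lemma \ref{l:error} and \eqref{e:upper},
\[
-C(n)\leq\cE(1)\leq\cE(r^2)+C(n,q)J\leq C(n)-\log(Nr^k)+C(n,q)J .
\]
Thus $N\leq C(n)e^{C(n,q)J}r^{-k}$, which proves part (1). \qed

\subsection{Existence of Densities}

\begin{proposition}\label{p:density}
Let $E$ be a compact set of Lebesgue measure zero which is flat above scale $0$, with $b(\cdot,r)\to0$ uniformly on $E$. Let $\mu$ be a probability measure on $E$ such that $\mu(B_r(y))\leq C_0r^k$ for all $y$ and $r$. Then for $\mu$-a.e.\ $x$ there is $\theta(x)>0$ such that each nonzero blow-up of $\mu$ at $x$ equals $\theta(x)\,\cH^k\res L$ for some linear $k$-plane $L$.
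\end{proposition}

\begin{proof}
\emph{Step 1: the initial trace of $uw$.} The growth bound makes $D(t)$ bounded. So by \eqref{e:upper}, both $\cE(t)$ and $\int(uw)^+dy$ are bounded above. Since
\[
\int_t^1\!\!\int F^-=\cE(t)-\cE(1)+\int_t^1\!\!\int F^+,
\]
Lemma \ref{l:error} shows that $F\in L^1(\R^n\times(0,1))$. Then $\cE$ is bounded on $(0,1]$, and hence so is $\int|uw|\,dy$. Let the finite signed measure $\sigma$ be a weak limit of $uw(\cdot,s_j)\,dy$ for some $s_j\to0$. Passing to the limit in Duhamel's formula from time $s_j$, we find
\begin{equation}\label{e:duhamel}
uw(\cdot,t)=\gamma_t*\sigma+\int_0^t\gamma_{t-s}*F(\cdot,s)\,ds .
\end{equation}

\emph{Step 2: $w$ is constant in the blow-up.} Let $\phi(y)=\int_0^1|F(y,s)|\,ds$. The finite measure $\phi\,dy$ is singular with respect to $\mu$. By the Lebesgue--Besicovitch differentiation theorem, for $\mu$-a.e.\ $x$ the number $\ell=\frac{d\sigma}{d\mu}(x)$ and the measure $\omega=|\sigma-\ell\mu|+\phi\,dy$ satisfy
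\[
\omega(B_r(x))=o\big(\mu(B_r(x))\big)=o(r^k)\qquad\text{as }r\to0 .
\]
Fix such a point $x\in E$. Subtract $\ell u=\gamma_t*(\ell\mu)$ from \eqref{e:duhamel}, take absolute values, and convolve with $\gamma_t$. Since $\gamma_\tau\leq2^{n/2}\gamma_{2t}$ for $t\leq\tau\leq2t$, we get
\begin{equation}\label{e:fatou}
\int u\,|w-\ell|(y,t)\,\gamma_t(y-x)\,dy\leq2^{n/2}\,\gamma_{2t}*\omega(x)=o\big(t^{\frac{k-n}2}\big)\qquad\text{as }t\to0 .
\end{equation}

Let $\nu=\lim\mu_j$ be a nonzero blow-up, where $\mu_j=\mu_{x,r_j}$. The definitions give
\[
u_{\mu_j}(y,t)=r_j^{n-k}\,u(x+r_jy,r_j^2t),\qquad w_{\mu_j}(y,t)=w(x+r_jy,r_j^2t).
\]
So \eqref{e:fatou} says that $\int u_{\mu_j}|w_{\mu_j}-\ell|\,\gamma_t\,dy\to0$ for each fixed $t$. The $\mu_j$ obey a common growth bound, so $u_{\mu_j}\to u_\nu>0$ and $\nabla u_{\mu_j}\to\nabla u_\nu$ pointwise. By Fatou's lemma, $w_\nu\equiv\ell$ on $\R^n\times(0,\infty)$. In particular $F_\nu\equiv0$.

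\emph{Step 3: the blow-up is flat.} By \eqref{e:flat}, each point of $r_j^{-1}(E-x)\cap B_R$, including the origin, lies within distance $(1+R)^{q/2}\sup_Eb(\cdot,r_j)^{1/2}$ of the plane $r_j^{-1}(L_{x,r_j}-x)$. This distance tends to zero. A subsequence of these planes therefore converges to a linear $k$-plane $L$ containing $\spt\nu$.

Apply Lemma \ref{l:identity} to $\nu$, with $P$ the projection onto $L$. Both $F_\nu$ and $\tr(P^\perp\Gamma)$ vanish, so $\Gamma\equiv P$. By \eqref{e:cov}, $\log u_\nu(\cdot,t)$ is affine on $L$. It is bounded above by the growth bound, so it is constant on $L$. Its normal derivatives vanish on $L$ too, because $a\in L$. The equation $w_\nu=\ell$ now reads
\[
(2\pi t)^{-k/2}\int_Le^{-|z-y|^2/2t}\,d\nu(z)=e^\ell\qquad\text{for all }y\in L,\ t>0 .
\]
Letting $t\to0$ gives $\nu=e^\ell\,\cH^k\res L$. We take $\theta(x)=e^\ell$.
\end{proof}

\subsection{Existence of Tangent Planes}

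We now prove part (2) of Theorem \ref{t:flat}. For $r\leq1$, the set $r^{-1}(S\cap\overline{B_r(y)}-y)$ is again $(q,J)$-flat above scale $0$. Applying part (1) to it, we obtain
\[
\cH^k(S\cap B_r(y))\leq C(n,q,J)\,r^k
\]
for all $y$ and $r\leq 1$. This includes the bound on $\cH^k(S)$, and so it holds for $r>1$ as well.

By Egorov's theorem, $S$ is the union of an $\cH^k$-null set and countably many compact sets $E$ of positive measure on which $b(\cdot,r)\to0$ uniformly. It suffices to show that such a set $E$ is rectifiable. Let $\mu=\cH^k(E)^{-1}\,\cH^k\res E$.

Let $T$ be an invertible linear map. The set $TE$ is flat above scale $0$, with planes $TL_{y,r}$ and with $b$ multiplied by a constant. So Proposition \ref{p:density} applies to $T_\#\mu$; denote its multiplicity by $\theta_T$. For $\mu$-a.e.\ $x$, the conclusion of the proposition holds for $T_\#\mu$ at $Tx$, simultaneously for all invertible $T$ with rational entries. Fix such an $x$ at which $\mu$ also has positive upper density, and put $\theta=\theta_{\Id}(x)$.

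Suppose that $\theta\,\cH^k\res L$ is a blow-up of $\mu$ at $x$. Its image under $T$ is a blow-up of $T_\#\mu$ at $Tx$, and
\[
T_\#(\theta\,\cH^k\res L)=\frac\theta{\operatorname{Jac}(T|_L)}\,\cH^k\res TL .
\]
Hence $\operatorname{Jac}(T|_L)=\theta/\theta_T(Tx)$, which does not depend on the blow-up. If $\theta\,\cH^k\res L'$ is a second blow-up, then $\operatorname{Jac}(T|_{L'})=\operatorname{Jac}(T|_L)$ for all invertible rational $T$, and by continuity for all linear maps $T$. Take for $T$ the orthogonal projection onto $L$. Its Jacobian on $L'$ is then $1$, which forces $L'=L$.

Thus $\mu$ has at most one nonzero blow-up at $x$. It has at least one, because the upper density is positive. The curve $r\mapsto\mu_{x,r}$ is continuous and stays in a compact metrizable set of measures, so its set of limit points as $r\to0$ is connected. Therefore zero is not a blow-up, and $\mu_{x,r}\to\theta\,\cH^k\res L$. By Section \ref{ss:blow}, $E$ is rectifiable. \qed

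\section{A Pointwise Best Approximation Theorem}

We return to a varifold satisfying \eqref{e:chart}, and show that its strata are flat in the sense of Definition \ref{d:flat}.

\begin{theorem}[Pointwise Best Approximation]\label{t:approx}
There is $\delta=\delta(n,\Lambda,\epsilon)\in(0,1)$ with the following property. If $0<r\leq\delta$ and $y\in\Sigma_{\delta r}$, there is an affine $k$-plane $L$ such that
\[
\delta\,\dist(x,L)^2\leq r^2\Big(2+\frac{|x-y|}r\Big)^{m+3}W(x,r)\qquad\text{for all }x\in\R^n .
\]
\end{theorem}

\subsection{Symmetry and Normal Directions}

The corresponding lemma in \cite{NV20} assumes that the ball is almost a cone. We avoid this assumption by passing to a tangent cone of the limit.

\begin{lemma}\label{l:nondeg}
There is $\delta=\delta(n,\Lambda,\epsilon)\in(0,1)$ such that, if $0<r\leq\delta$ and $y\in\Sigma_{\delta r}$, the quadratic form
\[
G_{y,r}(v)=r^{-m}\int_{B_r(y)}|N_zv|^2\,d\mu_I(z)
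\]
has at most $k$ eigenvalues smaller than $\delta$.
\end{lemma}

\begin{proof}
Otherwise there are $\delta_j\to0$, pairs $(g_j,I_j)$ satisfying \eqref{e:chart}, radii $r_j\leq\delta_j$, points $y_j\in\Sigma_{\delta_jr_j}(I_j)$ and $(k+1)$-planes $V_j$ on which $G_{y_j,r_j}(v)\leq\delta_j|v|^2$. By Theorem \ref{t:allard} we may assume that $V_j\to V$ and that $r_j^{-1}(I_j-y_j)\to I_\infty$, a stationary integral varifold in $(\R^n,g_\infty)$.

For $v\in V$ we have $N_zv=0$ almost everywhere on $I_\infty\res B_1$. This property passes to any tangent cone of $I_\infty$ at $0$, which is then $(k+1)$-symmetric by \eqref{e:inv}. Hence, for some $s\in(0,1)$, the $g_\infty$-ball of radius $s$ about $0$ is $(k+1,\epsilon)$-symmetric for $I_\infty$.

By \eqref{e:exp}, $(I_j)_{y_j,sr_j}\to(I_\infty)_{0,s}$ in suitable orthonormal frames. So for large $j$ the geodesic ball of radius $sr_j$ about $y_j$ is $(k+1,\epsilon)$-symmetric for $I_j$. This contradicts $y_j\in\Sigma_{\delta_jr_j}(I_j)$ once $\delta_j\leq s$.
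\end{proof}

\subsection{Proof of Theorem \ref{t:approx}}

For $y\in\overline B_1$ and $r\leq1$ consider
\[
Q_{y,r}(x)=r^{-m}\int_{B_r(y)}|N_z(x-z)|^2\,d\mu_I(z).
\]
On $B_r(y)$ we have $r+|z-x|\leq2r+|x-y|$. Comparing with \eqref{e:W}, we get
\begin{equation}\label{e:Q}
Q_{y,r}(x)\leq r^2\Big(2+\frac{|x-y|}r\Big)^{m+3}W(x,r).
\end{equation}
On the other hand, $Q_{y,r}$ is a nonnegative quadratic polynomial in $x$ whose leading part is $G_{y,r}$. It attains its minimum at some point $x_0$, and then $Q_{y,r}(x)\geq G_{y,r}(x-x_0)$. Let $L$ be the plane through $x_0$ spanned by eigenvectors for the $k$ smallest eigenvalues of $G_{y,r}$. Lemma \ref{l:nondeg} gives $G_{y,r}(x-x_0)\geq\delta\dist(x,L)^2$. \qed

\section{Proof of the Main Theorems for Varifolds with Bounded Mean Curvature}

We first check that for $0\leq r\leq\delta$,
\begin{equation}\label{e:isflat}
\Sigma_r\text{ is $(m+3,J)$-flat above scale $r/\delta$, with }J=J(n,\Lambda,\epsilon).
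\end{equation}
Take $b(x,s)=C(n,\delta)\,(W(x,s)+s)$. The first condition of Definition \ref{d:flat} follows from \eqref{e:Wint}. If $r/\delta<s\leq\delta$, then $\Sigma_r\subseteq\Sigma_{\delta s}$, and \eqref{e:flat} at scale $s$ follows from Theorem \ref{t:approx}. If $\delta<s\leq1$, any $k$-plane through $y$ will do, since $|x-y|^2\leq4\leq4\delta^{-3}s^3$.

\subsection{Proof of Theorem \ref{t:mink}}

By \eqref{e:isflat} and Theorem \ref{t:flat}(1), applied to a maximal separated subset,
\begin{equation}\label{e:cover}
\Sigma_r\text{ is covered by $C(n,\Lambda,\epsilon)\,r^{-k}$ balls of radius $r/\delta$, for }0<r\leq\delta .
\end{equation}
Use \eqref{e:incl} and sum over the charts. For $r\leq\rho\delta$ we find that the $r$-neighborhood of $S^k_{\epsilon,r}(I)$ has volume at most $C_\epsilon r^{n-k}$. For larger $r$ the estimate follows from $\Vol(B_1(p))\leq C(n,K)$. \qed

\subsection{Proof of Theorem \ref{t:eps}}

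The volume bound holds because $S^k_\epsilon(I)\subseteq S^k_{\epsilon,r}(I)$. The Hausdorff measure bound and rectifiability follow from \eqref{e:incl}, \eqref{e:isflat} with $r=0$, and Theorem \ref{t:flat}(2).

We turn to the tangent cones. By Egorov's theorem and Section \ref{ss:blow}, $\cH^k$-almost every $x\in\Sigma_0$ lies in a compact set $E\subseteq\Sigma_0$ such that $W(\cdot,r)\to0$ uniformly on $E$, and such that $(\cH^k\res E)_{x,r}$ converges to a positive multiple of $\cH^k\res V$ for some $k$-plane $V$.

Let $\bC=\lim r_j^{-1}(I-x)$ be any tangent cone at such a point, and let $v\in V$. There are $x_j\in E$ with $v_j=(x_j-x)/r_j\to v$. Write $x_j-x=(x_j-z)-(x-z)$ and use \eqref{e:Q}:
\[
G_{x,r_j}(v_j)\leq\frac2{r_j^2}\big(Q_{x,r_j}(x_j)+Q_{x,r_j}(x)\big)\leq2\,(2+|v_j|)^{m+3}\big(W(x_j,r_j)+W(x,r_j)\big)\longrightarrow0 .
\]
Thus $N_zv=0$ almost everywhere on $\bC\res B_1$, and $\bC$ is invariant along $v$ by \eqref{e:inv}. So every tangent cone at $x$ is invariant along $V$.

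If a second $k$-plane had this property, the tangent cones at $x$ would be $(k+1)$-symmetric. Some small ball about $x$ would then be $(k+1,\epsilon)$-symmetric, contrary to $x\in\Sigma_0$. \qed

\subsection{Proof of Theorem \ref{t:classical}}

By Theorem \ref{t:eps}, it suffices to recall why $S^k(I)\subseteq\bigcup_jS^k_{1/j}(I)$. If $x\in\spt\mu_I\cap B_1(p)$ is not in this union, there are radii $s_j\in(0,1)$ and $(k+1)$-symmetric varifolds $\bC_j$ with $d(I_{x,s_j},\bC_j)\to0$. Pass to a subsequence along which $s_j\to s$ and $I_{x,s_j}$ converges. The cones $\bC_j$ then converge to a $(k+1)$-symmetric varifold $\bC$, which agrees with $\lim I_{x,s_j}$ in the unit ball.

If $s=0$, then $\bC$ is a tangent cone at $x$. If $s>0$, then $I$ coincides with $\bC$ near $x$ in normal coordinates, and again $\bC$ is a tangent cone. In both cases $x\notin S^k(I)$. \qed

\section{Proof of the Main Theorem for Minimizing Hypersurfaces}

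We quote the $\epsilon$-regularity theorem of Cheeger and Naber \cite{CN}, which rests on the work of Simons and Federer and is also the input used in \cite{NV20}. For $I$ as in Theorem \ref{t:min}, there are $\epsilon,s_0>0$, depending only on $n$, $K$ and $\Lambda$, with the following property. If $x\in\spt\mu_I\cap B_1(p)$, $s\leq s_0$, and the geodesic ball $B_{2s}(x)$ is $(n-7,\epsilon)$-symmetric, then $r_I(x)\geq s$.

\begin{proof}[Proof of Theorem \ref{t:min}]
The varifold associated with $I$ is stationary. Take $k=n-8$, take $\epsilon$ as above, and choose $\rho\leq2s_0$ in Section \ref{ss:chart}. In the unit ball of each chart we then have $Z_r\subseteq\Sigma_{2r/\rho}$ and $\Sing(I)\cap B_1(p)\subseteq\Sigma_0$.

For small $r$, \eqref{e:cover} covers $B_r(Z_r)$ by $Cr^{8-n}$ balls of radius $Cr$. Each has volume at most $Cr^n$ and, by Lemma \ref{l:mono}, mass at most $Cr^{n-1}$. This gives the two estimates, which are trivial when $r$ is bounded below. The weak $L^7$ bounds follow since $|A|\leq r_I^{-1}$. The statement about $\Sing(I)$ follows from \eqref{e:isflat} and Theorem \ref{t:flat}(2).
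\end{proof}

\end{document}
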